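\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\setlist[enumerate]{label=\textnormal{(\arabic*)}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\hM}{\widehat{\mathfrak{M}}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\wt}{\mathrm{wt}\,}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Sew}{\mathrm{Sew}}

\title{Partition functions of all genera and\\ holomorphic vertex operator algebras}
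\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this article, we determine when a consistent collection of partition functions, one in each genus, comes from a holomorphic vertex operator algebra. For central charge $c\ge32$, we show that every modular invariant character without weight one term extends to such a collection. Thus modular invariance and factorization in higher genus put no further restriction on the spectrum. Witten's extremal partition functions exist in all genera, and the Friedan--Shenker geometrization conjecture, as formulated by Carpi and Codogni, fails for every $c\ge48$. We then prove a corrected statement for all $c$: a collection comes from a holomorphic vertex operator algebra if and only if it satisfies an exclusion principle, and from a unitary one if and only if it is reflection positive.

\vspace{.5em}
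\noindent{\bf Keywords}: Holomorphic vertex operator algebras, partition functions, sewing, extremal conformal field theories, Teichm\"uller modular forms.
\end{abstract}

\section{Introduction}
Let $V$ be a strongly rational vertex operator algebra (VOA) and let $G$ be a finite group of automorphisms. Orbifold theory produces new VOAs from $V^G$ and the twisted $V$-modules. Riesen \cite{Ri} has recently proved that $V^G$ is always strongly rational. For permutations of a tensor power, the twisted modules are known explicitly \cite{BDM}, and Lam and Yu \cite{LY} have extended this description to simple current extensions such as the Moonshine VOA $V^\natural$.

An orbifold or an extension is usually detected through a modular invariant partition function before it is constructed. Permutation-twisted modules live on branched covers, so the consistency of the permutation orbifolds of $V$ involves the partition functions of $V$ in every genus \cite{Ba}. One is led to ask whether consistent partition functions in all genera are enough to guarantee that a VOA exists.

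This is the problem of Friedan and Shenker \cite{FS}. It has a precise form in the holomorphic case. A holomorphic VOA of central charge $c$ defines sections $Z^V_g$ of $\lambda^{c/2}$ over the moduli spaces $\Mb_g$ of stable curves, and they factorize on the boundary \cite{Co,CC}. Carpi and Codogni conjecture that every factorizing collection of sections arises in this way \cite[Conjecture 10.6]{CC}. They also ask whether $\dim H^0(\Mb_g,\lambda^k)$ stabilizes as $g\to\infty$.

The best known test case is that of extremal VOAs, which have $c=24r$ and no nonvacuum primary vectors of weight at most $r$. Witten \cite{Wi} proposed them as duals of three-dimensional gravity and suggested testing their existence through partition functions of higher genus. Genus two was studied in \cite{GY,GKV}, and a sum over handlebodies in all genera was proposed in \cite{Yi}. As far as we know, no factorizing extremal collection in all genera was known for any $r\ge2$.

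Our results are the following.
\begin{enumerate}
\item Let $c\ge32$. Every modular invariant $q$-series that agrees with the Virasoro vacuum character below weight $m$, where $2\le m\le c/24+1$, is the genus one term of a factorizing collection with the same property in every genus (Theorem \ref{thm:ext}).
\item Consequently, extremal partition functions exist in all genera for every $r\ge2$. The conjecture of \cite{CC} is false for every $c\ge48$, and $\dim H^0(\Mb_g,\lambda^{c/2})$ is unbounded for every $c\ge32$ (Corollary \ref{cor:main}).
\item For every $c$, a factorizing collection comes from a holomorphic VOA if and only if certain alternating sums of its boundary coefficients vanish. It comes from a unitary one if and only if it is reflection positive (Theorem \ref{thm:rec}).
\end{enumerate}
We do not construct extremal VOAs. Our results show that any obstruction to their existence must lie in the alternating sums of (3). We also leave the original conjecture open for $c\le40$.

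The proof of (1) prescribes a section on a thickening of the boundary of $\Mb_g$ by Virasoro sewing, and extends it by the Kawamata--Viehweg vanishing theorem. Positivity of the same line bundles was used in \cite{Eb} to count Virasoro conformal blocks. The proof of (3) follows the characterization of partition functions of graphs by antisymmetrizers and by reflection positivity \cite{DGLRS,Sz}, in the categorical form of \cite{De,DR}. The passage from spheres to vertex operators follows Huang \cite{H1}. Finally we have to deduce $C_2$-cofiniteness from modular invariance, a direction explored in \cite{GK}.

The article is arranged as follows. Section 2 recalls the determinant line, sewing and the amplitudes of a holomorphic VOA. In Section 3, we show that sewing along the Virasoro vacuum module is intrinsic. Section 4 contains the extension theorem and Section 5 the reconstruction theorem. Some examples are given in Section 6.

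\section{Basics}
In this section, we fix our notation and collect the standard facts on curves that will be needed.

Throughout, $c$ is a positive multiple of $8$ and $k=c/2$. We write $M_w$ for the space of modular forms of weight $w$ on $SL_2(\Z)$, and set $\varphi(q)=\prod_{n\ge1}(1-q^n)$. A VOA is \emph{holomorphic} if it is of CFT type, self-dual, rational and $C_2$-cofinite, and has only one irreducible module. Invariant bilinear forms are those of \cite{FHL}, normalized by $(\vac,\vac)=1$.

\subsection{Factorizing systems}
A \emph{curve} is a complete nodal curve, possibly disconnected or unstable. Curves form a smooth stack $\fM$. Let $\lambda=\det R\pi_*\OO$ and $\LL=\lambda^k$. The line bundle $\LL$ is multiplicative on disjoint unions and canonically trivial in genus $0$. It is canonically unchanged by normalizing a node or by contracting a rational tail or bridge.

A section of $\LL$ over the connected curves of genus $g$ is a constant if $g=0$, an element of $M_k$ if $g=1$, and an element of $H^0(\Mb_g,\LL)$ if $g\ge2$. Indeed, such data pull back along stabilization (after a local choice of base point if $g=1$), and two sections that agree on smooth curves are equal. In particular, sections are unchanged by contracting tails and bridges.

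\begin{defn}
A section $F$ of $\LL$ on $\fM$ is \emph{multiplicative} if $F(\PP^1)=1$ and $F(C\sqcup C')=F(C)F(C')$. It is a \emph{factorizing system} if, in addition, $F(C)=F(\widetilde C)$ whenever $\widetilde C$ is the normalization of $C$ at a node.
\end{defn}

We write $F_g$ for the part of genus $g$. On the boundary of $\Mb_g$, a factorizing system restricts to $F_{g-1}$ and to the products $F_i\boxtimes F_{g-i}$. So $(F_g)$ is group-like in the terminology of \cite{CC}.

\subsection{The Virasoro action and sewing}
Let $\hM_r$ be the stack of curves with $r$ distinct smooth points and a formal coordinate $z_i$ at each. Over a $\C$-algebra $B$, such a curve is glued from the punctured curve $C^\circ$ and the lattice $D=\prod B[[z_i]]$ in $\KK=\prod B((z_i))$. The line $\lambda$ is the determinant of the complex $R\Gamma(C^\circ,\OO)\oplus D\to\KK$. Replacing $D$ by another lattice $\Lambda$ multiplies this line by the relative determinant $\det(\Lambda:D)$.

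An automorphism $\gamma$ of $\KK$ acts by regluing, and a trivialization of $\det(\gamma D:D)$ lifts it to $\lambda$. Infinitesimally, each marked point gives an action of the Virasoro algebra of central charge $c$ on the sections of $\LL$ \cite{ADKP,BS,DGT1}. The operator $L(-1)$ moves the point, and the $L(n)$ with $n\ge0$ change the coordinate. A section of $L(0)$-weight $n$ is multiplied by $t^n$ when $z$ is replaced by $z/t$.

Take two marked points with coordinates $x,y$, and let $q\in B$ be nilpotent. Then
\[
N=B[[x,y]]/(xy-q)\ \subset\ B((x))\times B((y))
\]
is a lattice. Gluing in $N$ instead of $B[[x]]\times B[[y]]$ is called \emph{sewing}. Taking nonnegative parts identifies $N$ with the pairs of power series having the same constant term. This trivializes $\det(N:D)$ up to sign, invariantly under the rescalings $(x,y,q)\mapsto(sx,ty,stq)$. We obtain an isomorphism $\sigma$ from the line $\LL$ of the sewn curve to that of the original curve. Sewing and Virasoro operators at different points commute.

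The \emph{standard sphere} is $\PP^1$ marked at $0,\infty$, with coordinates $z,1/z$.

\begin{lemma}\label{lem:sph}
\begin{enumerate}
\item Sew $\PP^1$ to a point of a curve $C$, using a M\"obius coordinate on $\PP^1$. The result contracts to $C$, and $\sigma$ is the canonical isomorphism.
\item Sew a standard sphere between two points, with parameters $q_1,q_2$. The result contracts to the curve sewn with parameter $q_1q_2$, compatibly with $\sigma$.
\item Consider a standard sphere, possibly with further marked points. Expand $z^{n+1}\partial_z$ at all marked points and add the corresponding Virasoro operators. Applied to any section of $\LL$, the sum vanishes at this sphere.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1) and (2), the two isomorphisms come from comparisons of lattices that do not involve the rest of the curve. Their ratio is therefore a unit of $\C[[q]]$ or $\C[[q_1,q_2]]$. It is invariant under rescaling and equals $1$ at the origin, so it is $1$.

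In (3), the vector field is regular on $C^\circ$. Hence it fixes the given point of $\hM_r$ and acts on the fiber of $\LL$ by a scalar. Marked points where the field is regular do not contribute to this scalar. So the scalar vanishes for $n=0$, and it vanishes for $n\ne0$ by rescaling $z$.
\end{proof}

\subsection{Amplitudes}
Let $V=\bigoplus_{n\in\N}V_n$ be a graded vector space with $\dim V_n<\infty$ and $V_0=\C\vac$. Suppose that $V$ carries a nondegenerate symmetric bilinear form for which the $V_n$ are orthogonal and $(\vac,\vac)=1$. Let $\Omega_n^V\in V_n\otimes V_n$ be the inverse form.

\begin{defn}
A \emph{system of amplitudes} on $V$ consists of linear maps $A:V^{\otimes r}\to H^0(\hM_r,\LL)$, $r\ge0$, with the following properties.
\begin{enumerate}[label=\textnormal{(A\arabic*)}]
\item $A$ commutes with permutations of the points and is multiplicative on disjoint unions. On the standard sphere it is the bilinear form.
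\item A point carrying $\vac$ may be forgotten.
\item If two points are sewn with parameter $q$, then $A(v_1,\dots,v_r)$ on the sewn curve corresponds under $\sigma$ to $\sum_{n}q^nA(v_1,\dots,v_r,\Omega^V_n)$.
\end{enumerate}
\end{defn}

The part with $r=0$ is a factorizing system. The following is the holomorphic case of the factorization and sewing theorems \cite{DGT1,DGT2,Gu}; see also \cite{Co,CC}.

\begin{prop}\label{prop:amp}
A holomorphic VOA $V$ of central charge $c$ has a system of amplitudes that commutes with the Virasoro actions and satisfies
\begin{equation}\label{eq:Y}
(w,Y(u,t)v)=A(w,u,v)
\end{equation}
on $\PP^1$ marked at $\infty,t,0$ with coordinates $1/z,z-t,z$. Its part with $r=0$ is the \emph{partition function} $Z^V=(Z^V_g)$.
\end{prop}

Let us explain the normalization. The coinvariants of $V$ form a line bundle, whose quotient by $\LL$ has a flat logarithmic connection. The residues vanish because the only irreducible module has weight $0$. As $\Mb_{g,n}$ is simply connected, the coinvariants are isomorphic to $\LL$, and $A$ is the quotient map. Both sides of (A3) are conformal blocks. Their ratio is killed by the Virasoro operators at auxiliary points and is invariant under rescaling, so it is constant. We scale the isomorphism in each genus so that the constant is $1$ for nonseparating nodes. Degenerating to rational curves shows that it is then $1$ for separating nodes too.

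By expanding at a stable curve with $3g-3$ nodes, we see that $Z^V_g$ is determined by \eqref{eq:Y}, (A3) and the Virasoro action.

Sewing the two points of the standard sphere gives the Tate curve. For $V=V_{E_8}$ we have $Z_1^V=E_4$ and $\sum_n q^n\dim V_n=E_4\varphi^{-8}$. Hence, on the Tate curve,
\begin{equation}\label{eq:tate}
\sigma\big(f\,(dz/z)^k\big)=f\,\varphi(q)^{-c}.
\end{equation}
In particular, $Z_1^V=\varphi^c\sum_nq^n\dim V_n$ for every holomorphic $V$.

\section{Sewing along the vacuum module}
In this section, we express the absence of primary vectors of small weight as a condition on a section of $\LL$, without reference to a VOA.

Let $W=L(c,0)$. Since $c>1$, this is the universal Virasoro vacuum module. Put $\Omega_n=\Omega^W_n$ and $\Omega=\sum_nq^n\Omega_n$. The pullback to $\hM_r$ of a section $F$ on $\fM$ is killed by all $L(n)$ with $n\ge-1$. So there is a unique map of Virasoro modules
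\[
W^{\otimes r}\to H^0(\hM_r,\LL),\qquad w\mapsto F[w],\qquad F[\vac\otimes\dots\otimes\vac]=F.
\]

Let $C$ be a curve over $B$, and let $e$ be a node with nilpotent smoothing parameter. \'Etale locally on $B$, choose $x,y,q$ such that the completed local ring at $e$ is $N$. Then $C$ is obtained by sewing a curve $\widetilde C\in\hM_2(B)$. Using $\sigma$, define
\[
\Sew_e(F)=\sum_{n\ge0}q^nF[\Omega_n](\widetilde C)\ \in\ \LL(C).
\]

\begin{lemma}\label{lem:desc}
$\Sew_e(F)$ does not depend on the choice of $x,y,q$.
\end{lemma}
\begin{proof}
It is unchanged by exchanging $x$ and $y$, since $\Omega_n$ is symmetric. It is unchanged by rescalings, since $\Omega_n$ has weight $n$ in each factor. Any other choice is obtained from these and a substitution $(x,y)\mapsto(ux,u^{-1}y)$ with $u\in N^\times$ \cite{Ka}. Let $H$ be the group of such substitutions. Each element of $H$ is a convergent product of a rescaling and of exponentials of $B$-multiples of
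\[
\ell_n=x^n(x\partial_x-y\partial_y),\qquad \ell_{-n}=y^n(x\partial_x-y\partial_y),\qquad n\ge1.
\]
Put $\ell_0=x\partial_x-y\partial_y$. Up to a common sign, $\ell_n$ and $\ell_{-n}$ act on $\KK$ as the Virasoro elements
\[
X_n=L(n)\otimes1-q^n\,1\otimes L(-n),\qquad X_{-n}=q^nL(-n)\otimes1-1\otimes L(n).
\]
These elements kill $\Omega$, by the invariance of the form on $W$.

It remains to check that they are the lifts compatible with $\sigma$. For $\gamma\in H$ we have $\gamma N=N$, so
\[
\det(\gamma D:D)=\det(\gamma D:\gamma N)\otimes\det(N:D)
\]
is canonically trivial. This lifts $H$ to the central extension, and by construction $\sigma$ is equivariant for the lift. The lift of $\ell_0$ is $X_0$, because our trivialization of $\det(N:D)$ is invariant under rescaling. For $n\ne0$, the lift of $\ell_n$ is an eigenvector of $\mathrm{ad}\,X_0$ with nonzero eigenvalue, so it is $X_n$. Thus a change of coordinates by $\gamma$ replaces $\Omega$ by $\gamma\Omega=\Omega$.
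\end{proof}

\begin{defn}
Let $F$ be a multiplicative section, defined at least on the curves whose connected components have genus at most $g$. We say that $F$ has \emph{gap} $m$ up to genus $g$ if
\begin{equation}\label{eq:gap}
F(C)=\Sew_e(F)
\end{equation}
for every family $C$ of such curves and every node $e$ with $q_e^m=0$.
\end{defn}

Gap $1$ means factorization. By Proposition \ref{prop:amp}, if a holomorphic VOA $V$ satisfies $V_n=W_n$ for $n<m$, then $Z^V$ has gap $m$. A system of gap $\lfloor c/24\rfloor+1$ is called \emph{extremal}.

\begin{lemma}\label{lem:check}
\begin{enumerate}
\item It suffices to check \eqref{eq:gap} on the open locus of connected curves with exactly one node.
\item Equation \eqref{eq:gap} always holds for a smooth curve with a rational tail attached.
\item A multiplicative section has gap $m$ up to genus $1$ if and only if
\begin{equation}\label{eq:g1}
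F_1\,\varphi(q)^{-c}\equiv\prod_{n\ge2}(1-q^n)^{-1}\pmod{q^m}.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By multiplicativity we may assume that the curve is connected. In smooth charts, the stack of curves with a chosen node satisfying $q^m=0$ is the product of $\mathrm{Spec}\,\C[q]/(q^m)$ with a smooth variety. A section that vanishes on a dense open subset of it is zero.

(2) The deformations of such a curve are obtained as in Lemma \ref{lem:sph}(1). By rescaling, $F[w]$ vanishes on $\PP^1$ with a M\"obius coordinate whenever $w$ has positive weight. So only $\Omega_0$ contributes, and the claim follows from that lemma.

(3) By (1) and (2), only the Tate curve has to be considered. On the standard sphere, $F[v\otimes w]=(v,w)$ by Lemma \ref{lem:sph}(3). Hence $F[\Omega_n]=\dim W_n$ there. Now apply \eqref{eq:tate}.
\end{proof}

\section{Extension to all genera}
In this section, we construct factorizing systems by induction on the genus.

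Let $\delta$ be the boundary of $\Mb_g$, where $g\ge2$. We use the following facts about this stack.
\begin{itemize}
\item Its canonical class is $K=13\lambda-2\delta$ \cite{HM}.
\item The class $a\lambda-b\delta$ is ample if $a>11b>0$ \cite{CH}, and hence nef if $a\ge11b\ge0$.
\item The class $\lambda$ is big, and $10\lambda-\delta$ is $\mathbb Q$-effective. For the latter, the product of the even theta constants gives an effective divisor of slope $8+2^{3-g}$.
\item There is a finite flat map $p:X\to\Mb_g$, \'etale over the smooth curves, such that $X$ is a smooth projective variety and the reduced preimage $\Delta$ of $\delta$ has normal crossings \cite{Lo}.
\end{itemize}

\begin{lemma}\label{lem:van}
If $c\ge32$ and $2\le m\le c/24+1$, then $H^1(\Mb_g,\LL(-m\delta))=0$.
\end{lemma}
\begin{proof}
We have $k\lambda-m\delta=K+P$ with $P=a\lambda-b\delta$, where $a=k-13>0$ and $b=m-2\ge0$. If $k<24$, then $b=0$. If $k\ge24$, then $11b\le11(k/12-1)\le a$. So $P$ is nef. It is big because $P=b(10\lambda-\delta)+(a-10b)\lambda$ and $a>10b$.

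The group $H^{3g-4}(\Mb_g,-P)$ is a direct summand of $H^{3g-4}(X,-p^*P)$, which vanishes by the Kawamata--Viehweg theorem. Serre duality gives the claim.
\end{proof}

\begin{thm}\label{thm:ext}
Let $c\ge32$, $2\le m\le c/24+1$ and $g\ge2$. If $F_1,\dots,F_{g-1}$ have gap $m$ up to genus $g-1$, then there is a section $F_g$ such that $F_1,\dots,F_g$ have gap $m$ up to genus $g$. It is unique up to adding an arbitrary element of $H^0(\Mb_g,\LL(-m\delta))$.

In particular, every $F_1\in M_k$ satisfying \eqref{eq:g1} extends to a factorizing system of gap $m$.
\end{thm}
\begin{proof}
In an \'etale chart of $\Mb_g$, let $q_e$ be the smoothing parameters of the nodes. They are part of a system of coordinates, and $m\delta$ is defined by $\prod_eq_e^m=0$.

Normalizing a node of a stable curve of genus $g$ leaves components of smaller genus. So $G_e=\Sew_e(F)$ is defined. By Lemma \ref{lem:desc}, it is a canonical section of $\LL$ modulo $q_e^m$.

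Let $e\ne e'$, and work modulo $(q_e^m,q_{e'}^m)$. On the curve obtained by undoing the node $e$, we have $F=\Sew_{e'}(F)$ by hypothesis. The Virasoro operators at the two new points do not change the neighborhood of $e'$, and they commute with $\Sew_{e'}$. Applying them gives
\[
G_e\equiv\sum_{i,j<m}q_e^{\,i}\,q_{e'}^{\,j}\,F[\Omega_i\otimes\Omega_j],
\]
where the right side is evaluated on the curve with both nodes undone. This expression is symmetric in the two nodes, so $G_e\equiv G_{e'}$.

Since the $q_e^m$ are powers of distinct coordinates, the $G_e$ glue to a unique section modulo $\prod_eq_e^m$. The construction is canonical, so it defines $G\in H^0(m\delta,\LL)$. By Lemma \ref{lem:van}, $G$ is the restriction of some $F_g\in H^0(\Mb_g,\LL)$. The possible $F_g$ form a torsor under $H^0(\Mb_g,\LL(-m\delta))$.

By construction, \eqref{eq:gap} holds for stable curves of genus $g$. A connected curve of genus $g$ with one node is either stable or a smooth curve with a rational tail. So Lemma \ref{lem:check}(1) and (2) give \eqref{eq:gap} in general. The last assertion follows by induction from Lemma \ref{lem:check}(3).
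\end{proof}

\begin{cor}\label{cor:main}
\begin{enumerate}
\item For every $c\ge32$, there are uncountably many extremal factorizing systems.
\item For every $c\ge48$, there are factorizing systems that are not partition functions of holomorphic VOAs.
\item For every $c\ge32$, $\dim H^0(\Mb_g,\lambda^{c/2})\to\infty$ as $g\to\infty$.
\end{enumerate}
\end{cor}
\begin{proof}
Since $4\mid k$, the first $\lfloor k/12\rfloor+1$ coefficients of an element of $M_k$ can be prescribed arbitrarily.

(1) Let $m=\lfloor k/12\rfloor+1$, so that $8m\le k$. There is a form $F_1$ satisfying \eqref{eq:g1}, and Theorem \ref{thm:ext} extends it. The trigonal divisor in $\Mb_5$ has class $8\lambda-\delta_0-4\delta_1-6\delta_2$ \cite{HM}. So there is a nonzero section $\xi$ of $\lambda^8(-\delta)$. We may add to $F_5$ any multiple of $\xi^m(Z_5^{V_{E_8}})^{(k-8m)/4}$ and then continue the induction.

(2) Take $m=2$, and choose $F_1$ so that $F_1\varphi^{-c}=1+\frac12q^2+\cdots$. This is not a graded dimension.

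(3) A factorizing system is a character of the monoid of pairs $(C,\ell)$, $\ell\in\LL(C)^*$, under disjoint union. Distinct characters are linearly independent. For finitely many systems, independence is witnessed on finitely many curves. By factorization, these can be replaced by connected stable curves of any given large genus $g$: contract or discard the unstable parts, join the components, and add nonseparating nodes. Now use (1).
\end{proof}

For larger $c$, the freedom in Theorem \ref{thm:ext} can be described more precisely. Let $\mathcal G_g$ be the set of connected trivalent graphs with $2g-2$ vertices and no nontrivial automorphism. Each is the dual graph of a unique stable curve, and $|\mathcal G_g|=g^{g+o(g)}$ by \cite{Bo}.

\begin{prop}\label{prop:graphs}
If $m\ge2$ and $k>11m+2$, then a section of $\LL(-m\delta)$ on $\Mb_g$ can take arbitrary values at the points of $\mathcal G_g$. In particular, $\dim H^0(\Mb_g,\LL)\ge g^{g+o(g)}$ for $c\ge56$.
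\end{prop}
\begin{proof}
We have $k\lambda-m\delta=K+\delta+P$ with $P=(k-13)\lambda-(m-1)\delta$ ample. Moreover, $p^*(K+\delta)=K_X+\Delta$. The points over $\mathcal G_g$ form a finite set $S$ of log canonical centers of $(X,\Delta)$. By the Ambro--Fujino vanishing theorem \cite[Theorem 2.2]{Fu}, $H^1(X,\mathcal I_S(K_X+\Delta+p^*P))=0$. So we can prescribe the values on $S$ and then take the trace under $p$.
\end{proof}

\section{Reconstruction}
In this section, we characterize the partition functions of holomorphic VOAs among all factorizing systems. Here $c$ is any positive multiple of $8$, and $F$ is a factorizing system.

For $\pi\in S_d$, sew the $i$-th point of $\hM_{2d}$ to the $(d+\pi(i))$-th point with parameter $q_i$, for $1\le i\le d$. Let $F_{n,\pi}\in H^0(\hM_{2d},\LL)$ be the coefficient of $(q_1\cdots q_d)^n$ in the resulting expansion of $F$.

\begin{defn}
$F$ satisfies the \emph{exclusion principle} if for every $n\in\N$ there is a $d$ such that
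\[
\sum_{\pi\in S_d}\mathrm{sgn}(\pi)\,F_{n,\pi}=0.
\]
\end{defn}

A \emph{diagram} consists of a curve $C\in\hM_r(\C)$, a vector $\ell\in\LL(C)^*$, a weight in $\N$ for each marked point, and a set of disjoint pairs of points of equal weight. The pairs are \emph{edges}, and the other marked points are \emph{legs}.

A diagram without legs has a value. We sew along the edges with independent parameters, take the coefficient of $\prod_eq_e^{n_e}$ in $F$, where $n_e$ is the weight of $e$, and apply $\ell$. If the legs of diagrams $E$ and $E'$ have the same sequence of weights, we join corresponding legs and call the value $\langle E,E'\rangle$. Complex conjugation acts on diagrams.

\begin{defn}
$F$ is \emph{reflection positive} if $\langle E,\overline E\rangle\ge0$ for every linear combination $E$ of diagrams with a given sequence of leg weights.
\end{defn}

\begin{thm}\label{thm:rec}
Let $F$ be a factorizing system.
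\begin{enumerate}
\item $F=Z^V$ for a holomorphic VOA $V$ if and only if $F$ satisfies the exclusion principle.
\item $F=Z^V$ for a unitary holomorphic VOA $V$ if and only if $F$ is reflection positive.
\end{enumerate}
\end{thm}

The proof occupies the rest of this section.

\subsection{From partition functions to amplitudes}
Define a category $\mathcal D$ as follows. Its objects are finite sequences in $\N$. Morphisms $\mathbf a\to\mathbf b$ are linear combinations of diagrams with legs $\mathbf a\sqcup\mathbf b$, modulo the radical of $\langle\ ,\ \rangle$. Composition joins legs, and the tensor product is disjoint union.

By Lemma \ref{lem:sph}(2), the standard sphere with weights $(n,n')$ is zero for $n\ne n'$, and is the identity of $(n)$ for $n=n'$. The same sphere makes $(n)$ self-dual, with a symmetric pairing. Thus $\mathcal D$ is a rigid symmetric category. Its unit has endomorphism ring $\C$ by multiplicativity.

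By factorization, an edge of weight $0$ can be deleted. So the sphere with one point of weight $0$ is an isomorphism from the unit to $(0)$. Since sewing at different points commutes, the exclusion principle says exactly that each $(n)$ has a vanishing exterior power.

\begin{lemma}\label{lem:tann}
If $F$ satisfies the exclusion principle, then it is the part with $r=0$ of a system of amplitudes.
\end{lemma}
\begin{proof}
Adjoin direct sums and summands to $\mathcal D$. Having a vanishing exterior power is preserved by direct sums, summands and tensor products, so every object $X$ has one. Hence $\dim X\in\N$, and the trace on $\mathrm{End}(X)$ is a pseudocharacter. By \cite{Ro}, it is the trace of a finite dimensional semisimple representation of $\mathrm{End}(X)$. The trace form is nondegenerate by the construction of $\mathcal D$, so this representation is faithful. Therefore all endomorphism algebras are finite dimensional and semisimple, and the category is semisimple abelian.

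By Deligne's theorem \cite[Theorem 7.1]{De}, the category is Tannakian. It is countably generated and $\C$ is uncountable and algebraically closed, so it has a fiber functor to complex vector spaces. Let $V_n$ be the image of $(n)$. It carries a nondegenerate symmetric form, and $V_0=\C\vac$.

A curve $C\in\hM_r(\C)$ with weights $\mathbf n$ gives an element of $\mathrm{Hom}(\mathbf n,\emptyset)\otimes\LL(C)$. The fiber functor turns it into a map $A(C):V_{n_1}\otimes\dots\otimes V_{n_r}\to\LL(C)$. The space $\mathrm{Hom}(\mathbf n,\emptyset)$ is finite dimensional, and its dual is spanned by the functionals $\langle\,\cdot\,,E\rangle$. For each diagram $E$, the function $C\mapsto\langle C,E\rangle$ is a section of $\LL$. Hence $A$ takes values in $H^0(\hM_r,\LL)$.

Properties (A1)--(A3) can be tested against diagrams $E$. Then (A1) and (A2) follow from the remarks above. Property (A3) becomes the statement that sewing at different points commutes.
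\end{proof}

\subsection{From amplitudes to vertex operators}
\begin{lemma}\label{lem:voa}
Let $A$ be a system of amplitudes on $V$. Then \eqref{eq:Y} makes $V$ a simple VOA of CFT type and central charge $c$. The given form is invariant, and $A$ commutes with the Virasoro actions.
\end{lemma}
\begin{proof}
Sew the point $\infty$ of a standard sphere to a point of $C$ with coordinate $x$. The resulting family extends over the affine $q$-line, as a blow-up of $C\times\mathbb A^1$. For $q\ne0$ its fiber is $C$ with the coordinate $x/q$. By (A3) and Lemma \ref{lem:sph}(1), $A(v,\dots)$ has $L(0)$-weight $\wt v$ at this point.

Define $L(n)v$ by letting $(w,L(n)v)$ be the value of $L(n)\cdot A(w,v)$ on the standard sphere, with $L(n)$ acting at the point that carries $v$. Apply $L(n)$ to (A3) at the point $0$ of the attached sphere, and compare powers of $q$. We find that $L(n)v$ has weight $\wt v-n$, and that
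\[
L(n)\cdot A(v,\dots)=A(L(n)v,\dots)
\]
on every curve. So $V$ is a Virasoro module of central charge $c$. By (A2), $L(n)\vac=0$ for $n\ge-1$.

By rescaling, \eqref{eq:Y} is a multiple of $t^{\wt w-\wt u-\wt v}$, so $Y(u,t)v\in V((t))$. The vacuum and creation axioms follow from (A2). Since $L(-1)$ moves the point, $Y(L(-1)u,t)=\partial_tY(u,t)$.

The amplitude $A(w,u_1,u_2,v)$ at $\infty,t_1,t_2,0$ is a rational function with poles only at $t_i=0$ and $t_1=t_2$. By (A3) and Lemma \ref{lem:sph}(1), its expansions at the three degenerations are
\[
(w,Y(u_1,t_1)Y(u_2,t_2)v),\quad (w,Y(u_2,t_2)Y(u_1,t_1)v),\quad (w,Y(Y(u_1,t_1-t_2)u_2,t_2)v).
\]
The third shows that the pole at $t_1=t_2$ has order at most $\wt u_1+\wt u_2$. The first two then give locality.

Lemma \ref{lem:sph}(3) gives
\[
[L(n),Y(u,t)]=\sum_{j\ge0}\binom{n+1}{j}t^{n+1-j}\,Y(L(j-1)u,t).
\]
For $n=-1$, this completes the axioms of a vertex algebra. It also shows that $\sum_nL(n)t^{-n-2}$ is local with respect to every $Y(u,t)$. By the uniqueness theorem for vertex algebras, this field is $Y(\omega,t)$ with $\omega=L(-2)\vac$.

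Finally, apply $z\mapsto1/z$ to \eqref{eq:Y}. The change of coordinate at $t$ acts by $e^{tL(1)}(-t^{-2})^{L(0)}$, so the form is invariant. A VOA of CFT type with a nondegenerate invariant form is simple.
\end{proof}

\subsection{Cofiniteness}
We keep the notation of Lemma \ref{lem:voa}. Let $T=\exp(\sum_{n\ge1}t_nL(n))$ be Zhu's operator for the change of coordinate from $z-1$ to $\log z$ \cite{Zh}. We only need that $t_2=-1/12\ne0$. Put
\[
f(v)=\varphi(q)^c\,\tr_V\,o(v)q^{L(0)},
\]
where $o(v)$ is the zero mode. Evaluate $A$ on elliptic curves with their flat coordinate. By (A3) and \eqref{eq:tate},
\begin{equation}\label{eq:mod}
f(Tv)\in M_{k+n}\qquad\text{for }v\in V_n.
\end{equation}

\begin{lemma}\label{lem:c2}
$V$ is $C_2$-cofinite.
\end{lemma}
\begin{proof}
Let $U=C_2(V)^\perp$. It is killed by $L(1)$ and by $L(n)$ for $n\ge3$. The operator $L(2)$ preserves $U$, and is the transpose of multiplication by $\omega$ on $V/C_2(V)$.

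By skew symmetry and invariance, $(Y(u,t)a,b)$ is a combination of terms $(u,a'_jb')$ with $\wt a'\le\wt a$ and $\wt b'\le\wt b$. If $\wt a+\wt b<\wt u$, only terms with $j\le-2$ can be nonzero. Thus
\begin{equation}\label{eq:low}
(Y(u,t)a,b)=0\qquad\text{if }u\in U\text{ and }\wt a+\wt b<\wt u.
\end{equation}

\noindent\textbf{Step 1.} \emph{$V/C_2(V)$ is finitely generated over $\C[\omega]$.}

It suffices to bound the weight $n\ge1$ of a nonzero $u\in U$ with $L(2)u=0$. Such a $u$ is primary, so $Tu=u$. Choose $v\in V_n$ with $(u,v)\ne0$. Let $\Phi(s,\tau)$ be the amplitude on $\C/2\pi i(\Z+\Z\tau)$ with $u$ at $s$ and $v$ at $0$.

The function $\Phi$ is elliptic in $s$ and modular of weight $k+2n$. Its only poles are at the lattice points, and its Laurent series at $0$ begins with $\pm(u,v)F_1s^{-2n}$. So it has $2n$ zeros for general $\tau$. Degenerate to a cycle of two spheres, one carrying $u$ and the other $v$. By (A3), Lemma \ref{lem:sph}(2) and \eqref{eq:tate},
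\[
\Phi=\varphi(q)^c\sum_{i,j\ge0}\tr\big(\pi_iY(u,1)\pi_jY(Tv,1)\pi_i\big)\,(qe^s)^i\,(e^{-s})^j,
\]
where $\pi_i$ is the projection onto $V_i$. By \eqref{eq:low}, only terms with $i+j\ge n$ occur.

The modular group permutes the three half-periods transitively. So for general $\tau$, $\Phi$ vanishes to the same order $\nu$ at each of them, and $3\nu\le2n$. The product of the values of $\partial_s^\nu\Phi$ at the three half-periods is a nonzero element of $M_{3(k+2n+\nu)}$. The factor with $e^s=-1$ is holomorphic at the cusp. Each of the two factors with $e^s=\pm q^{-1/2}$ is $O(q^{n/2})$. The valence formula gives
\[
12n\le3(k+2n+\nu)\le3k+8n.
\]
Hence $n\le3k/4$.

\medskip
\noindent\textbf{Step 2.} \emph{$\omega$ is nilpotent in $V/C_2(V)$.}

Otherwise there is a graded $\C[\omega]$-linear map $V/C_2(V)\to\C[\omega]$ sending $\vac$ to $1$. Dually, there are $u_i\in U\cap V_{2i}$ with $u_0=\vac$ and $L(2)u_i=u_{i-1}$. Put
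\[
\Psi(\mu)=\sum_{i\ge0}f(Tu_i)\mu^i,\qquad \Theta(\mu)=\sum_{i\ge0}f(u_i)\mu^i.
\]
On $U$ we have $T=e^{t_2L(2)}$, so $\Psi=e^{t_2\mu}\Theta$. By \eqref{eq:low}, $f(u_i)=O(q^i)$. For $j\ge0$, consider
\[
P_j(\mu)=\Psi^{(j)}(\mu)\Psi(-\mu)=\big((\partial_\mu+t_2)^j\Theta\big)(\mu)\,\Theta(-\mu).
\]
Its coefficient of $\mu^i$ lies in $M_{2(i+j+k)}$ by \eqref{eq:mod}, and is $O(q^i)$. So $P_j$ is a polynomial of degree at most $(j+k)/5$. It is nonzero because $P_j(0)=t_2^{\,j}+O(q)$.

The rational functions $r_j=P_j/P_0=\Psi^{(j)}/\Psi$ satisfy $r_{j+1}=r_j'+r_jr_1$. Suppose that $r_1\sim h\mu^e$ as $\mu\to\infty$, with $h\ne0$.

If $e<0$, then $\deg r_j\le-j$, so $P_j=0$ for large $j$. This is impossible. If $e\ge0$, then $r_j\sim h^j\mu^{je}$, and the bound on $\deg P_j$ forces $e=0$.

Thus $h$ is a meromorphic modular form of weight $2$. If $a$ is the leading coefficient of $P_0$, then $h^ja$ is that of $P_j$. So $h^ja$ is holomorphic for all $j$, also at the cusp. Therefore $h\in M_2=0$, a contradiction.

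The two steps together prove the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rec}]
(1) If $F=Z^V$, then (A3) shows that the exclusion principle holds with $d=\dim V_n+1$.

Conversely, suppose that it holds. Lemmas \ref{lem:tann}, \ref{lem:voa} and \ref{lem:c2} give a simple, self-dual, $C_2$-cofinite VOA $V$ of CFT type. By \eqref{eq:mod}, the one-point trace function of $V$ is fixed by the modular transformation $S$.

A simple $C_2$-cofinite VOA is rational if the $S$-transform of this function is a linear combination of the trace functions of irreducible modules \cite[Main Theorem 1.2]{WY}. So $V$ is rational. The trace functions of the irreducible modules are linearly independent \cite{Zh}, and every entry of the vacuum row of the $S$-matrix is nonzero \cite{H2}. Hence $V$ is the only irreducible module.

Both $F$ and $Z^V$ come from amplitudes that satisfy \eqref{eq:Y} and commute with the Virasoro actions. So $F=Z^V$.

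(2) Let $V$ be unitary. Then it has an antilinear automorphism $\theta$ for which $(\theta u,v)$ is a positive definite Hermitian form. A diagram $E$ defines a tensor through the amplitudes of $V$, and $\overline E$ defines the $\theta$-conjugate tensor. So $\langle E,\overline E\rangle$ is a squared norm.

Conversely, let $F$ be reflection positive, and let $d_n$ be the dimension of $(n)$ in $\mathcal D$. The antisymmetrizing idempotent $E$ on $d$ strands of weight $n$ satisfies $\langle E,\overline E\rangle=\binom{d_n}{d}$. These numbers are nonnegative for all $d$, so $d_n\in\N$. For $d=d_n+1$, the Cauchy--Schwarz inequality gives $E=0$ in $\mathcal D$. So the exclusion principle holds.

Conjugation makes the semisimple category of Lemma \ref{lem:tann} a symmetric $C^*$-category. Its generators are self-dual through symmetric pairings, so all its objects are even. By \cite{DR}, the fiber functor can be chosen to be a $*$-functor to Hilbert spaces. The bilinear form on $V_n$ then defines an antiunitary involution $\theta$, and $(\theta u,v)$ is the inner product. Conjugate diagrams give $\theta$-conjugate tensors. Applying this to the real spheres that define $Y$ and $L(n)$ shows that $\theta$ is an antilinear automorphism. Thus $V$ is unitary.
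\end{proof}

\section{Explicit examples}
In this section, we apply the results to central charge $48$ and to tensor powers of the Moonshine VOA.

\begin{exa}
Let $c=48$ and $J=j-744$. For any $a\in\C$, the function
\[
J^2-393768+a=q^{-2}+a+42987520\,q+\cdots,
\]
multiplied by $\eta^{48}$, satisfies \eqref{eq:g1} with $m=2$. By Theorem \ref{thm:ext}, it extends to all genera. This includes negative and nonintegral values of $a$, although $a$ would be the dimension of $V_2$.

For $a=1$ we may take $m=3$, and we obtain Witten's extremal partition function. The extension is not unique in genus $5$, where one may add a multiple of $\xi^3$. Lin and Pei \cite{LP} show that the Stolz--Teichner conjecture excludes an extremal VOA with $c=48$. If that prediction is correct, then all these extremal systems violate the exclusion principle.
\end{exa}

\begin{exa}
No finite number of genera can guarantee that a system comes from a VOA. Let $V=(V^\natural)^{\otimes3}$, so that $k=36$ and $Z^V$ has gap $2$. Fix $g_0\ge1$ and put $F_g=Z^V_g$ for $g\le g_0$.

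For each $g>g_0$ and $\Gamma\in\mathcal G_g$, construct the corresponding stable curve from copies of $\PP^1$ marked at $0,1,\infty$, with fixed M\"obius coordinates defined over $\mathbb Q$. By Theorem \ref{thm:ext} and Proposition \ref{prop:graphs}, we can choose $F_g$ so that the coefficients of $\prod_eq_e^2$ at all these curves are algebraically independent over $\mathbb Q$.

For the partition function of a holomorphic VOA $V'$, each such coefficient is a contraction of copies of one tensor in $(V_2')^{\otimes3}$. So they all lie in a finitely generated field. Hence $F$ is not the partition function of any holomorphic VOA, although it agrees with $Z^V$ up to genus $g_0$.
\end{exa}

\begin{rem}
The bound $c\ge32$ comes from the inequality $c/2>13$, where $13$ is the coefficient of $\lambda$ in the canonical class. For $V^\natural$ itself we have $\LL(-2\delta)=K-\lambda$, and Lemma \ref{lem:van} does not apply. Two systems of gap $2$ with $c=24$ would first differ by a section of $K-\lambda$, giving an effective divisor of slope at most $6$. Such divisors are not expected to exist; see \cite{Co,CC} for the relation with the uniqueness of $V^\natural$.
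\end{rem}

\end{document}
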